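\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\renewcommand{\theenumi}{\roman{enumi}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\kk}{\Bbbk}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\BQ}{\operatorname{B}_{\QQ}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\defi}[1]{{\upshape\sffamily #1}}

\title{The cone of Betti diagrams over a complete intersection of quadrics}
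\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly which diagrams are, up to a multiple, Betti diagrams
over a complete intersection of quadrics, in every dimension, codimension
and characteristic. They are the diagrams that have finitely many rows,
each eventually polynomial, and satisfy an explicit family of linear
inequalities. All extremal rays of the resulting cone are pure. In
codimension at least three these rays do not span the cone, and we
construct a family of modules with two infinite linear strands that
supplies the missing generators.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Over a polynomial ring, the cone spanned by the Betti diagrams of graded
modules is generated by the diagrams of pure resolutions. This was
conjectured by Boij and S\"oderberg \cite{BS1} and proved in
\cite{EFW,ES1,BS2}. Berkesch, Burke, Erman and Gibbons \cite{BBEG}
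described the corresponding cone over $\kk[x,y]/\langle f\rangle$ for a
quadric $f$, where resolutions may be infinite. Later work treats two
quadrics in two variables \cite{Gi}, Cohen--Macaulay modules over rational
normal curves \cite{KS}, Cohen--Macaulay rings of minimal multiplicity and
dimension at most one \cite{GS,AK}, and modules of finite projective
dimension \cite{IMW}. Pure resolutions over quadric hypersurfaces were
constructed in characteristic zero by Erman and Sam in rank one
\cite[\S3]{ErS}, and by Sam and VandeBogert in odd rank \cite{SV}.

In this paper we describe the cone over every complete intersection of
quadrics. Throughout, $\kk$ is any field, $n,c\geq0$, and
\[
R=\kk[x_1,\dots,x_{n+c}]/\langle f_1,\dots,f_c\rangle
\]
for a regular sequence of quadrics $f_1,\dots,f_c$. Modules are finitely
generated and graded. A \defi{diagram} is an array
$\beta=(\beta_{i,j})_{i\geq0,\,j\in\ZZ}$. The entry $\beta_{i,j}$ lies in
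\defi{column} $i$, \defi{row} $j-i$ and \defi{degree} $j$. The Betti
diagram $\beta(M)$ has entries $\dim\Tor_i^R(M,\kk)_j$, and $\BQ(R)$ is the
set of nonnegative rational combinations of Betti diagrams.

Our main result describes $\BQ(R)$ itself, and not only its closure. The
functionals $\Phi_{y,\tau}$ that appear in it are finite sums whose
coefficients count tableaux; they are defined in \S\ref{sec:cones}.

\begin{theorem}\label{thm:main}
A diagram $\beta$ with nonnegative rational entries has a positive
multiple that is the Betti diagram of an $R$-module if and only if
\begin{enumerate}
\item $\beta$ has finitely many nonzero rows, and the entries of each row
are eventually given by a polynomial in the column index; and
\item $\Phi_{y,\tau}(\beta)\geq0$ for all $(y,\tau)$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:cones} gives a second description, by explicit
generators. We also find the extremal rays. For $n=c=1$ the next statement
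is \cite[Theorem~1.2]{BBEG}.

\begin{theorem}\label{thm:rays}
The extremal rays of $\BQ(R)$ are spanned by
\begin{enumerate}
\item one pure diagram $\pi(d_0,\dots,d_p)$ for each sequence
$d_0<\dots<d_p$ with $p\leq n$;
\item one pure diagram $\pi(d,s)$, with Betti numbers of polynomial growth
of degree $s-1$, for each $1\leq s\leq c$ and each infinite sequence
$d=(d_0<d_1<\cdots)$ that omits fewer than $s$ of the integers greater than
$d_n$.
\end{enumerate}
These rays span $\BQ(R)$ if and only if $c\leq2$.
\end{theorem}

Thus something new happens in codimension three. Over
$\kk[z_1,z_2,z_3]/\langle z_1^2,z_2^2,z_3^2\rangle$, the cyclic module
defined by $z_1$ and $z_2z_3$ has Betti diagram
\begin{equation}\label{eq:example}
\begin{pmatrix}1&1&1&1&1&\cdots\\-&1&3&6&10&\cdots\end{pmatrix}.
\end{equation}
This is an infinite series of pure diagrams, but not a finite sum of them.
Eisenbud and Schreyer met the same behavior for cohomology tables of
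coherent sheaves \cite{ES2}, and Erman and Sam asked which of their series
come from sheaves \cite[\S1.2]{ErS}. The main work of this paper is to
answer the analogous question over $R$. We construct modules whose Betti
diagrams, like \eqref{eq:example}, are pure at first and then fork into two
infinite rows. We then show that these absorb the infinite part of every
series with polynomial rows. Hypercohomology tables with several infinite
rows are also the subject of conjectures of Fl\o ystad \cite{Fl}.

Ananthnarayan, Javadekar and Kumar \cite{AJK} show that a ring whose
extremal Betti diagrams are all pure is Koszul. They also show that, in the
presence of a linear pair of exact zerodivisors, pure diagrams can span the
cone only if the $h$-polynomial has degree at most two.
Theorem~\ref{thm:rays} gives the converse of their first result for
complete intersections, and it shows that the two purity properties are
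different. We do not treat equations of higher degree, where nonpure
extremal rays occur \cite[Proposition~1.4]{BBEG}. Nor do we determine which
multiples of a diagram are realized.

In \S\ref{sec:cones} we define the generators and the functionals, and we
construct the modules. In \S\ref{sec:series} we expand a solution of the
inequalities as a series, and in \S\ref{sec:finite} we turn that series
into a finite sum. Extremal rays and algorithms are discussed in
\S\ref{sec:rays}. Appendix~\ref{sec:hecke} contains the construction of
pure resolutions.

\section{Resolutions over complete intersections of quadrics}
\label{sec:cones}

Let $\VV$ be the $\QQ$-vector space of diagrams that satisfy
Theorem~\ref{thm:main}(i). Set
\[
h(t)=\frac{(1+t)^c}{(1-t)^n},\qquad
P_\beta(t)=\sum_{i,j}(-1)^i\beta_{i,j}t^j,\qquad H_\beta=hP_\beta .
\]
Then $H_{\beta(M)}$ is the Hilbert series of $M$.

\begin{defn}
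A \defi{degree sequence} is a strictly increasing sequence of integers
$d=(d_0,d_1,\dots)$ such that $d_i-i$ is eventually equal to a constant
$\rho=\rho(d)$. Its \defi{gaps} are the integers greater than $d_0$ that it
omits. The number of gaps greater than $d_i$ is
$\lambda_i=\lambda_i(d)=\rho-d_i+i$. For $i\geq0$ we define the partition
\[
\lambda^{(i)}=(\lambda_0+1,\dots,\lambda_{i-1}+1,
\lambda_{i+1},\lambda_{i+2},\dots).
\]
Degree sequences are ordered termwise, and $d\setminus g$ is the sequence
obtained by deleting a finite set $g$ of terms.
\end{defn}

Take an ordered alphabet of $n$ even letters followed by $s$ odd letters.
An \defi{$(n|s)$-tableau} of shape $\mu=(\mu_1,\mu_2,\dots)$ is a filling
that increases weakly along rows and columns, with no even letter repeated
in a column and no odd letter repeated in a row. One exists if and only if
$\mu_{n+1}\leq s$: fill row $i\leq n$ with the $i$th even letter, and each
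later row with an initial segment of the odd letters. The number of
tableaux is the Jacobi--Trudi determinant $\det(h_{\mu_i-i+l})_{i,l}$,
where $\sum h_jt^j=(1+t)^s/(1-t)^n$; see \cite{BR} and
\cite[I.5, Example~23]{Mac}.

If $\lambda_n<s$, then every $\lambda^{(i)}$ admits a tableau. Choose $T>n$
with $\lambda_{T-1}=0$. The last row of a tableau $\Theta$ of shape
$\lambda^{(T)}$ is a single odd letter $z(\Theta)$, which can be the first
odd letter. For $i\geq T$,
\begin{equation}\label{eq:words}
\parbox{0.82\textwidth}{a tableau of shape $\lambda^{(i)}$ is a tableau
$\Theta$ of shape $\lambda^{(T)}$ together with a weakly increasing word of
length $i-T$ in the letters $\geq z(\Theta)$.}
\end{equation}
So the number of tableaux is eventually a polynomial in $i$ of degree
exactly $s-1$.

\begin{defn}\label{def:diagrams}
We define three families of diagrams. Entries not mentioned are zero.
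\begin{enumerate}
\item For $d_0<\dots<d_p$ with $p\leq n$, the diagram $\pi(d_0,\dots,d_p)$
has $(0,d_0)$-entry $1$ and, for $1\leq i\leq p$, has $(i,d_i)$-entry
$\prod_{l\neq0,i}|d_l-d_0|/|d_l-d_i|$.
\item For $\lambda_n(d)<s\leq c$, the $(i,d_i)$-entry of $\pi(d,s)$ is the
number of $(n|s)$-tableaux of shape $\lambda^{(i)}$, divided by the number
of shape $\lambda^{(0)}$.
\item Let $k,m,s\geq1$ satisfy $k+m+s\leq c$ and $\lambda_n(d)<m+s$, and
let $\ell\geq|\lambda^{(k-1)}|$. The \defi{weight} $w(\Theta)$ of an
$(n|m+s)$-tableau is the number of its entries that are among the first $m$
odd letters. The \defi{forked diagram} $\sigma(d;k,m,s,\ell)$ has entries
\[
\sigma_{i-b,\,d_i}=\sum_{\Theta\text{ of shape }\lambda^{(i)}}
\dim H^b\bigl(\PP^k,\cO(\ell-w(\Theta))\bigr)\qquad(b=0,k).
\]
\end{enumerate}
We call the diagrams in (i) and (ii) \defi{pure}. For any degree sequence
$d$, put $\pi_d=\pi(d,c)$ if $\lambda_n(d)<c$, and
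$\pi_d=\pi(d_0,\dots,d_n)$ otherwise. Let $\pi^!_d$ be defined in the same
way with $n$ and $c$ exchanged.
\end{defn}

The diagram in (i) is the only one supported on the positions $(i,d_i)$,
$i\leq p$, with first entry $1$ and with $(1-t)^p$ dividing $P_\beta$.
These are the Herzog--K\"uhl equations.

We now define the functionals. Let $y$ be a degree sequence and let $\tau$
satisfy $y_{\tau+1}=y_\tau+1$. Call the terms $y_i$ with $i\neq\tau,\tau+1$
\defi{roots}, and let $\nu(j)$ be the number of roots less than $j$. List
the other integers as $j_0>j_1>\cdots$. Then $\delta=(-j_0,-j_1,\dots)$ is
a degree sequence, and
\[
\lambda_r(\delta)=\nu(j_r),\qquad\rho(\delta)=\nu(j_0)-j_0=-\rho(y)-1.
\]
Put $\omega(j_r)=(\pi^!_\delta)_{r,\delta_r}$, and put $\omega(j)=0$ if $j$
is a root. By Definition~\ref{def:diagrams},
\begin{equation}\label{eq:omega}
\omega(j_r)>0\quad\text{if $r\leq c$ or if $\nu(j_c)<n$.}
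\end{equation}
We define
\[
\Phi_{y,\tau}(\beta)=\sum_{i\geq0}\ \sum_{j\leq y_i}
(-1)^{i-\nu(j)}\,\omega(j)\,\beta_{i,j}.
\]
The sum is finite on $\VV$ because $\omega(j)=0$ for $j>j_0$.

\begin{example}
If $n=c=1$, $y=(0,1,3,4,\dots)$ and $\tau=0$, then $\Phi_{y,\tau}$
restricts to $2\beta_{0,0}-2\beta_{1,1}+\beta_{2,2}$ on diagrams with no
negative rows. This is the functional $\gamma_0$ of \cite{BBEG}.
\end{example}

\begin{theorem}\label{thm:cones}
Let $D\subseteq\VV$ be the cone spanned by the pure and the forked
diagrams. Let $F\subseteq\VV$ be the cone defined by the inequalities
$\beta_{i,j}\geq0$ and $\Phi_{y,\tau}(\beta)\geq0$. Then $D=\BQ(R)=F$.
\end{theorem}

This contains Theorem~\ref{thm:main}, since Betti diagrams add under direct
sums. We prove $D\subseteq\BQ(R)\subseteq F\subseteq D$ in
Lemmas~\ref{lem:DB}, \ref{lem:BF} and \ref{lem:FD}.

We first change the ring. A \defi{skew algebra of type $(n|c)$} has
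generators $x_1,\dots,x_{n+c}$ of degree one and relations
$x_ix_j=\varepsilon_{ij}x_jx_i$ for $i<j$ and $x_i^2=0$ for $i>n$, where
$\varepsilon_{ij}=\pm1$. It is Koszul and isomorphic to its opposite. Its
quadratic dual is a skew algebra of type $(c|n)$ with the opposite signs.
We refer to \cite[Chapter~2]{PoP} for Koszul duality. Write
\[
B_{n|c}=\kk[x_1,\dots,x_n]\otimes\Lambda(z_1,\dots,z_c),\qquad K=\kk(q),
\]
with $q$ an indeterminate. The next lemma uses the construction of Ulrich
modules in \cite{HUB}.

\begin{lemma}\label{lem:rings}
Let $B=B_{n|c}$. Then $\BQ(R)=\BQ(B)\subseteq\VV$, and this cone contains
the Betti diagram of every finite length module over $B\otimes K$.
\end{lemma}

\begin{proof}
Finite field extensions do not change the cone, by extension and
restriction of scalars. Two algebras also have the same cone if there is a
nonzero bimodule over them that is free of finite rank on each side, with
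bases in degree $0$. Indeed, tensoring with it multiplies Betti diagrams by
a constant.

For skew algebras $B,B'$ of one type, choose invertible $u\times u$
matrices with $A_iA_j=\varepsilon_{ij}\varepsilon'_{ij}A_jA_i$; tensor
products of $2\times2$ matrices will do. Letting $x_i\in B$ act by
$x_i\otimes A_i$ makes $B'\otimes\kk^u$ such a bimodule. One skew algebra
is a commutative complete intersection, so it remains to compare two
complete intersections $R=S/\langle f_i\rangle$ and
$R'=S'/\langle f_i'\rangle$ with the same $n$ and $c$.

After a finite extension, choose linear systems of parameters $l_j$ of $R$
and $l_j'$ of $R'$. The quotient of $S\otimes S'$ by the forms $l_j-l_j'$
and $f_i-f_i'$ is finite over $S$ and over $S'$, so these forms are a
regular sequence. Write $f_i-f_i'=\sum a_rb_r$ with $a_r,b_r$ linear. On an
exterior algebra, multiplication by $a$ plus contraction with $b$ is a
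linear matrix $C_i$ with $C_i^2=f_i-f_i'$. Let
$U_0=(S\otimes S')/\langle l_j-l_j'\rangle$, and let $U_i$ be the cokernel
of $C_i$ on a direct sum of copies of $U_{i-1}$. Inductively, $f_i-f_i'$ is
regular on $U_{i-1}$, so $C_i$ is injective, and by the mapping cone $U_i$
is Cohen--Macaulay of dimension $n+2c-i$ with a linear resolution. Thus
$U_c$ has dimension $n+c$ and regularity $0$. It is therefore free over $S$
and over $S'$, with bases in degree $0$. The required bimodule is
$U_c/\langle f_i\rangle U_c=U_c/\langle f'_i\rangle U_c$.

Betti diagrams over $R$ have finitely many rows by \cite[Theorem~1]{AE}.
If $M$ is a $B$-module of finite length, the rows of $\beta(M)$ are the
Hilbert functions of the cohomology modules of the Koszul complex
$B^!\otimes M^*$. These are finitely generated over the polynomial ring
$\kk[\zeta]\subseteq B^!$ on the duals of the $z_i$, so the rows are
eventually polynomial. For general $M$, each row of $\beta(M)$ is a row of
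$\beta(M/M_{\geq N})$ for $N\gg0$. Hence $\BQ(B)\subseteq\VV$.

Finally, a finite length module over $B\otimes K$ has a free model over
some $A=\kk[q,1/g]$. The cohomology of its Koszul complex is finitely
generated over $A[\zeta]$, so it becomes $A$-flat after we invert one more
element. The fiber at a closed point then has the same Betti diagram, and
it is defined over a finite extension of $\kk$.
\end{proof}

The following form of the construction of \cite{EFW} is proved in
Appendix~\ref{sec:hecke}.

\begin{prop}\label{prop:pure}
Let $B$ be a skew algebra of type $(n|s)$ over $K$, and let $d$ be a degree
sequence. There is a $B$-module, concentrated in degrees
$d_0,\dots,\rho(d)$, whose minimal free resolution has $i$th term generated
in degree $d_i$, with a basis indexed by the $(n|s)$-tableaux of shape
$\lambda^{(i)}$. The resolution is homogeneous for the $\ZZ^{n+s}$-grading
in which each basis element has the content of its tableau as its degree.
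\end{prop}

For the forked diagrams we vary such a module over a projective space and
take global sections. The use of multiplication of polynomials is borrowed
from \cite[\S5]{ES1}.

\begin{lemma}\label{lem:DB}
We have $D\subseteq\BQ(R)$.
\end{lemma}

\begin{proof}
We work over $K$, as Lemma~\ref{lem:rings} allows. Extension of scalars
from $B_{p|s}$ to $B_{n|c}$ is flat and preserves Betti diagrams.
Proposition~\ref{prop:pure} for type $(n|s)$ realizes $\pi(d,s)$. For type
$(p|0)$ and the sequence $(d_0,\dots,d_p,d_p+1,\dots)$, it realizes
$\pi(d_0,\dots,d_p)$.

For $\sigma(d;k,m,s,\ell)$ we may assume $c=k+m+s$. Let $B=B_{n|c}$, and
let $B'=B_{n|m+s}$ have odd variables $u_1,\dots,u_m,z_1,\dots,z_s$. Let
$N$ be the $B'$-module of Proposition~\ref{prop:pure}. Give the $u_r$ and
the coordinates $\xi_0,\dots,\xi_k$ of $\PP^k$ weight one, and map
$B'\to B[\xi]$ by fixing the $x_i$ and $z_i$ and sending
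\[
u_r\longmapsto\sum_{b=0}^k\xi_b\,z_{s+r+b}.
\]
At every point of $\PP^k$ these $m$ linear forms are independent, because
a product of nonzero polynomials is nonzero. So $B\otimes\cO$ is locally
free over $B'\otimes\cO$, with a basis in degrees $0,\dots,k$. Extend the
resolution of $N$ to $B[\xi]$, sheafify with respect to the weight, and
twist by $\cO(\ell)$. We get a resolution with terms
\[
B(-d_i)\otimes\mathcal E_i,\qquad
\mathcal E_i=\bigoplus_{\Theta\text{ of shape }\lambda^{(i)}}
\cO(\ell-w(\Theta)),
\]
of a coherent sheaf $\cN$ of graded $B$-modules that is concentrated in
degrees $d_0,\dots,\rho+k$. The bound on $\ell$ gives
$H^k(\mathcal E_i)=0$ for $i<k$, so $\cN$ has no higher cohomology.

Let $M=H^0(\cN)$. The degree $j$ part of the Koszul complex that computes
$\Tor^B(M,K)$ is the complex of sections of a finite complex of acyclic
sheaves, built in the same way from $\cN$. The only homology of the latter
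is $\mathcal E_i$, in position $i$, if $j=d_i$. It is exact if $j$ is not a
term of $d$. Hence $\Tor^B_{i-b}(M,K)_{d_i}=H^b(\mathcal E_i)$, and
$\beta(M)=\sigma(d;k,m,s,\ell)$.
\end{proof}

The proof also bounds the Hilbert series. For $c=k+m+s$ we have
\begin{equation}\label{eq:degrees}
\deg H_{\sigma(d;k,m,s,\ell)}\leq\rho(d)+k,
\end{equation}
and in general
\begin{equation}\label{eq:hilbert}
\deg H_{\pi(d,s)}\leq\rho(d)+c-s,\qquad\deg H_{\pi_d}\leq\rho(d),\qquad
0\leq H_{\pi_d}\leq t^{d_0}h .
\end{equation}
The last inequalities hold coefficientwise. For the middle one, note that
$H_{\pi(d_0,\dots,d_n)}$ has degree $d_n-n+c$.

The inequalities come from the pairing method of \cite{ES1,EE}, with a pure
resolution over the Koszul dual algebra in place of a supernatural bundle.

\begin{lemma}\label{lem:BF}
We have $\BQ(R)\subseteq F$. Moreover, $\Phi_{y,\tau}(\pi_d)=0$ whenever
$d\leq y$.
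\end{lemma}

\begin{proof}
Let $M$ be a module over $B=B_{n|c}\otimes K$, with minimal free resolution
$M_\bullet$. By Proposition~\ref{prop:pure} and \eqref{eq:hilbert}, there
is a finite length $B^!$-module $L$, zero in degrees above $\rho(\delta)$,
whose Betti diagram is a positive multiple of $\pi^!_\delta$. We rescale
$\omega$ by this multiple. Koszul duality gives a finite linear complex $E$
of free $B$-modules, with $E_r=B(-r)\otimes L_r^*$, whose homology is
$\Ext_{B^!}(L,K)$. In internal degree $-j$ this homology has dimension
$\omega(j)$ and lies in position $\rho(\delta)-\nu(j)$.

Consider the finite dimensional complex $(M_\bullet\otimes E)_0$, with
positions lowered by $\rho(\delta)$. It is quasi-isomorphic to
$(M\otimes E)_0$, so it is exact in positive positions. Decompose it by the
degree $j$ of the generators of $M_\bullet$. The differential of $E$
preserves $j$, and that of $M_\bullet$ strictly lowers $j$. Cancelling the
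first differential leaves a homotopy equivalent complex
$C=\bigoplus_jC^j$, whose differential strictly lowers $j$, with
\[
\dim C^j_r=\omega(j)\,\beta_{r+\nu(j),\,j}(M).
\]
Put $a=y_\tau$, and let $j$ be a nonroot. The condition $j\leq y_i$ says
that $i-\nu(j)$ is at least $0$, $1$ or $2$, according as $j\leq a$,
$j=a+1$ or $j>a+1$. Therefore
\[
\Phi_{y,\tau}(\beta(M))=\dim C_0^{\leq a}-\dim C_1^{\leq a+1}
+\sum_{r\geq2}(-1)^r\dim C_r .
\]
The last sum is the dimension of the kernel of $C_1\to C_0$. This map sends
$C_1^{\leq a+1}$ into $C_0^{\leq a}$, so the total is nonnegative.

If $\beta(M)$ is a multiple of $\pi_d$ with $d\leq y$, then
$\Phi_{y,\tau}(\beta(M))$ is the full Euler characteristic of $C$. By
\eqref{eq:hilbert}, $M$ vanishes in degrees at least
$\rho(y)+1=-\rho(\delta)$. So $(M\otimes E)_0=0$, and the Euler
characteristic is zero.
\end{proof}

\section{Series of pure diagrams}\label{sec:series}

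From now on we allow real coefficients. We begin with the diagrams obtained
from a fixed sequence by making $k$ distant gaps. Fix $d$ and $k\geq0$ with
$\lambda_n(d)+k<c$, and write $\rho=\rho(d)$. Fix an integer $G$ greater
than $0$, $d_n$, $\rho+k$ and all gaps of $d$. Let $\cG$ be the set of
integer tuples $g=(g_1<\dots<g_k)$ with $g_1\geq G$.

Let $\cQ$ be the space of Laurent series $P$, supported on the terms of
$d$, such that $hP$ is a Laurent polynomial of degree at most $\rho+k$.
Since $\rho+k+n-c<G$, the coefficient of $t^j$ in $P$ for $j\geq G$ is
$(-1)^{j-\rho}v(j)$, for a polynomial $v$ of degree less than $c$. Let
$\cP=\cP(d,k)$ be the space of these polynomials. For $g\in\cG$, let
$v_g\in\cP$ be the polynomial of $\pi_{d\setminus g}$.

\begin{lemma}\label{lem:space}
\begin{enumerate}
\item The map $\cQ\to\cP$ is bijective. The polynomials of $\pi(d,s)$, for
$c-k\leq s\leq c$, form a basis of $\cP$ and have degrees $s-1$.
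\item On $[G,\infty)\cap\ZZ$, the polynomial $v_g$ vanishes exactly on $g$
and otherwise has sign $(-1)^{\#\{l\,:\,g_l<j\}}$ at $j$. An element of
$\cP$ can be prescribed uniquely at any $k+1$ integers $\geq G$.
\item The $v_g$ form a bounded subset of $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $k=0$, and suppose that $P\in\cQ$ has no term $t^{d_0}$. Take any
$p$ with $\lambda_{p+1}=0$. The coefficients of
$t^{\rho+1},\dots,t^{\rho+p}$ in $hP$ vanish. These are linear equations
for the coefficients of $t^{d_1},\dots,t^{d_p}$ in $P$, with matrix
$(h_{\lambda_i-i+l})$. Its determinant counts the $(n|c)$-tableaux of shape
$\lambda^{(0)}$ and is nonzero. Hence $P=0$, and $\dim\cQ=1$.

In general, apply this to $d\setminus g$. The elements of $\cQ$ whose
polynomials vanish on $g$ are the multiples of $P_{\pi_{d\setminus g}}$.
The signs of $v_g$ are read off from the positions of the entries of
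$\pi_{d\setminus g}$. So only the zero element of $\cQ$ vanishes at $k+1$
points, and $\dim\cQ\leq k+1$. The $k+1$ diagrams in (i) give elements of
$\cQ$ by \eqref{eq:hilbert}, with the stated degrees by \eqref{eq:words}.
This proves (i) and (ii), and (iii) follows from \eqref{eq:hilbert}.
\end{proof}

We will use the following observation several times. Suppose that a
polynomial of degree at most $N$, with bounded coefficients, has roots
$a_1,\dots,a_r\geq1$. Then
\begin{equation}\label{eq:roots}
\text{its quotient by $\textstyle\prod(1-x/a_l)$ has degree at most $N-r$
and bounded coefficients,}
\end{equation}
as one sees by dividing power series. In particular, if the $a_l$ tend to
infinity, any limit polynomial has degree at most $N-r$.

\begin{prop}\label{prop:series}
Every $\beta\in F$ is an entrywise convergent series of pure diagrams, with
positive and summable coefficients. Among the $\pi(d,s)$ that occur, the
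pairs $(d,\rho(d)-s)$ are totally ordered termwise.
\end{prop}

\begin{proof}
Let the rows of $\beta$ lie in $[A,A']$, and fix $J\geq A'$. We first
decompose $\beta$ in degrees at most $J$, by the greedy method of
\cite{BS1,ES1}.

Suppose we have subtracted nonnegative multiples of $\pi_z$ for an
increasing list of sequences $z\leq d$. Let $\beta'\geq0$ be the remainder
in degrees at most $J$. Let $\mu_i$ be the least degree of a nonzero entry
in column $i$ of $\beta'$, or $\infty$ if there is none. We maintain that
$d_i\leq\mu_i$ and that $d$ contains every integer greater than $J$. At the
start $d=(A,A+1,\dots)$. Assume $\beta'\neq0$, and let $p$ be its last
nonzero column.

We claim that $\mu_0<\dots<\mu_p$. If not, let $\tau<p$ be maximal with
$\mu_\tau\geq\mu_{\tau+1}$, and put $a=\mu_{\tau+1}-1$. Then
\[
y'=(d_0,\dots,d_{\tau-1},a,\mu_{\tau+1},\dots,\mu_p,J+1,J+2,\dots)
\]
is a degree sequence with $d\leq y'$. Put $r=\max(y'_n-n+c,\ a-\tau)$ and
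$y_i=\min(y'_i,i+r)$. Then $y_i=y_i'$ for $i\leq\max(n,\tau+1)$, and every
gap of $y$ is a gap of $y'$. So $\Phi_{y,\tau}$ involves only degrees at
most $J$. For each $z$ used so far, the sequence
$\bar z_i=\min(z_i,\,i+z_n-n+c)$ satisfies $\pi_{\bar z}=\pi_z$ and
$\bar z\leq y$. Lemma~\ref{lem:BF} gives
\[
0\leq\Phi_{y,\tau}(\beta)=\Phi_{y,\tau}(\beta')
=-\omega(a+1)\,\beta'_{\tau+1,a+1}.
\]
For the last equality, a nonzero entry of $\beta'$ with $j\leq y_i$ has
$i\neq\tau$ and $j=y_i$, and then $j$ is a root unless $i=\tau+1$. If
$\tau+1\geq n$, at most $c$ nonroots exceed $a+1$. If $\tau+1<n$, at most
$c$ nonroots exceed $y_n$, so $\nu(j_c)<n$. In both cases $\omega(a+1)>0$
by \eqref{eq:omega}. This contradiction proves the claim.

Replace $d$ by $(\mu_0,\dots,\mu_p,J+1,\dots)$, which is at least $d$.
Subtract the largest multiple of $\pi_d$ that keeps $\beta'$ nonnegative.
This kills an entry, so the process ends.

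Let $b$ be the sum of column $0$ of $\beta$. We have found a nondecreasing
step function $\theta\mapsto z^J(\theta)$ on $(0,b)$ such that
$\beta=\int_0^b\pi_{z^J(\theta)}\,d\theta$ in degrees at most $J$. By
Helly's selection theorem, we may pass to a subsequence of $J$ along which
every $z_i^J(\theta)$ and every $\rho(z^J(\theta))$ converges in
$\ZZ\cup\{\infty\}$. Each entry of $\pi_{z^J(\theta)}$ is bounded by
\eqref{eq:hilbert}. Fix $\theta$ and write $d_i=\lim z_i^J(\theta)$. We
identify the limit of $\pi_{z^J(\theta)}$ in three cases.

Suppose that $d_p<\infty=d_{p+1}$ with $p<n$. Terms $z_i^J\leq J$ lie in
rows at most $A'$, so $z^J=(d_0,\dots,d_p,J+1,\dots)$ for large $J$. Let
$Q_J$ be the part of $P_{\pi_{z^J}}$ in degrees at most $d_p$. As
$\rho(z^J)=J-p$, the Hilbert polynomial of $hQ_J$ vanishes at
$J-p+1,\dots,J$. By \eqref{eq:roots}, for any limit $Q$ of the $Q_J$, the
Hilbert polynomial of $hQ$ has degree at most $n-1-p$. Thus $(1-t)^p$
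divides $Q$, and the limit diagram is $\pi(d_0,\dots,d_p)$.

If $d_n<\infty$ and $\lim\rho(z^J)\geq d_n-n+c$, then
$\pi_{z^J}=\pi(d_0,\dots,d_n)$ for large $J$.

Otherwise $d$ is a degree sequence and $\lim\rho(z^J)=\rho(d)+k$, where
$\lambda_n(d)+k<c$. Then $z^J=d\setminus g$ for large $J$, with $k$ gaps
$g$ that tend to infinity. By \eqref{eq:roots}, any limit of the $v_g$ has
degree at most $c-k-1$. By Lemma~\ref{lem:space}, the limit diagram is
$\pi(d,s)$ with $s=c-k$. Here $\rho(d)-s=\lim\rho(z^J)-c$.

Dominated convergence now gives the series, and monotonicity in $\theta$
gives the total order.
\end{proof}

\section{From series to finite sums}\label{sec:finite}

Keep the notation $d,\rho,k,G,\cG,\cP$ of \S\ref{sec:series}, with
$k\geq1$. All functions below are defined on integers. Call a diagram $X$
\defi{adapted} if $P_X\in\cQ$, its entries in degrees less than $G$ lie at
the positions $(i,d_i)$, and its other entries lie in rows
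$\rho,\dots,\rho+k$. Let $v_X\in\cP$ be its polynomial. For $j\geq G$ put
\[
X_l(j)=\sum_{r=0}^{l-1}(-1)^rX_{j-\rho-r,\,j}\qquad(1\leq l\leq k).
\]
Then $X$ is determined by $v_X$ and $X_1,\dots,X_k$. For
$X=\pi_{d\setminus g}$, the function $X_l$ equals $v_g$ on $[G,g_l]$ and is
zero on $[g_l,\infty)$.

\begin{lemma}\label{lem:local}
Let $X$ be a convergent nonnegative combination of diagrams
$\pi_{d\setminus g'}$ with $g'\in\cG$. Let $g\in\cG$ and $l$ satisfy
$g_l+2<g_{l+1}$, where $g_{k+1}=\infty$. Let $v\in\cP$ satisfy
$v(g_r)=X_r(g_r)$ for all $r$ and $v(g_l+1)=X_l(g_l+1)$. Then
$(-1)^l(v-X_l)(g_l+2)\geq0$.
\end{lemma}

\begin{proof}
Let $y$ be obtained from $d$ by deleting $g_l+2$ and the $g_r$ with
$r\neq l$, and let $y_\tau=g_l$. On adapted diagrams, $\Phi_{y,\tau}$ is a
linear form in the $k+2$ values $X_r(g_r)$, $X_l(g_l+1)$ and $X_l(g_l+2)$.
The coefficient of the last is $(-1)^{l-1}\omega(g_l+2)$, and
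$\omega(g_l+2)>0$ by \eqref{eq:omega}. If $g'_1>g_k+2$, then
$d\setminus g'\leq y$, so the form vanishes when every $X_r$ is replaced by
$v_{g'}$. Such $v_{g'}$ span $\cP$. We may therefore subtract $v$ from
every $X_r$, and Lemma~\ref{lem:BF} gives
\[
0\leq\Phi_{y,\tau}(X)=(-1)^{l-1}\omega(g_l+2)\,(X_l-v)(g_l+2).\qedhere
\]
\end{proof}

Say that an adapted diagram $X$ is \defi{$g$-bounded} if $X_l=v_X$ on
$[G,g_l]$ for all $l$. Its \defi{corners} are the numbers
$(-1)^l(v_X-X_l)(g_l+1)$, for those $l$ with $g_l+1<g_{l+1}$. The next
proof is a finite version of the algorithm of \cite{ES2}.

\begin{lemma}\label{lem:splice}
Let $X$ be $g$-bounded with nonnegative corners. Suppose there is a finite
nonnegative combination $X'$ of diagrams $\pi_{d\setminus g'}$ such that
$X_l=X'_l$ on $[g_l,\infty)$ for all $l$. Then $X$ is also such a finite
combination.
\end{lemma}

\begin{proof}
Choose $J>g_k$ such that every $X'_l$ vanishes on $[J,\infty)$. In this
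proof set $g_{k+1}=J+k+1$, and consider only the corners allowed by this
convention.

Subtracting a multiple of $\pi_{d\setminus g}$ keeps $X$ $g$-bounded and
does not change $X_l$ on $[g_l,\infty)$. The corners of
$\pi_{d\setminus g}$ are positive. So we may subtract a nonnegative
multiple that makes one corner, say the $l$th, equal to zero and leaves the
others nonnegative. Then $X$ remains bounded when $g_l$ is raised by one.
In terms of the old $g$, two new corners can appear. One is
$(-1)^l(v_X-X'_l)(g_l+2)$, which is nonnegative by Lemma~\ref{lem:local}
applied to $X'$. The other appears when $g_{l-1}+1=g_l$. It equals
$(-1)^{l-1}(X'_l-X'_{l-1})(g_l)$, which is an entry of $X'$.

We repeat this until $g=(J+1,\dots,J+k)$. The last step raises $g_1$ from
$J$ to $J+1$. At that point $v_X$ vanishes at $J,\dots,J+k$. So $v_X=0$,
and then $X=0$.
\end{proof}

We next consider diagrams with $X_1=\dots=X_k$. Put $e=c-k-1$, so that the
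nonzero elements of $\cP$ have degrees $e,\dots,e+k$. For a function $f$ on
$[G,\infty)$, let $v^a\in\cP$ agree with $f$ at $a,\dots,a+k$, and set
\[
Lf(a)=(-1)^k(v^a-f)(a+k+1).
\]
Call $f$ \defi{convex} for $\cP$ if $Lf\geq0$. Write $[a]=(a+1,\dots,a+k)$
and $\Delta f(a)=f(a+1)-f(a)$.

\begin{lemma}\label{lem:convex}
\begin{enumerate}
\item We have $L=(-\Delta)^{k+1}+\sum_{r\leq k}b_r(a)\Delta^r$, where
$b_r(a)\to0$ as $a\to\infty$. If $f$ is a monic polynomial of degree $p$,
then
\[
Lf(a)=(\kappa_p+o(1))\,a^{p-k-1},\qquad\kappa_p=\prod_{r=0}^k(e+r-p).
\]
\item If $f$ is eventually zero or eventually a polynomial of degree less
than $e$, then
\[
f(j)=\sum_{a\geq j}\gamma_a\,v_{[a]}(j)\qquad(j\geq G),
\]
where $\gamma_a$ is a positive multiple of $Lf(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $L$ has the stated form for some $b_r(a)$, and it kills $\cP$.
For a monic polynomial $v$ of degree $p$, the quantity
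$a^{r-p}\Delta^rv(a)$ tends to the falling factorial $(p)_r$. The matrix
$((e+l)_r)_{0\leq l,r\leq k}$ is invertible. Applying $L$ to a basis of
$\cP$ therefore shows that each $a^{k+1-r}b_r(a)$ converges. It follows
that $a^{k+1-p}Lf(a)$ tends to a polynomial in $p$ of degree $k+1$, with
leading coefficient $(-1)^{k+1}$ and roots $e,\dots,e+k$. This is
$\kappa_p$.

For (ii), the difference $v^a-v^{a+1}$ vanishes on $[a]$, so it equals
$\gamma_av_{[a]}$. Evaluating at $a+k+1$ shows that $\gamma_a$ is a
positive multiple of $Lf(a)$. By the same invertible matrix, the
coordinates of $v^a$ in a basis of $\cP$ are $O(a^{\deg f-e})$, so
$v^a\to0$. Now telescope, starting from $f(j)=v^j(j)$.
\end{proof}

The next lemma is the central step. It says that forked diagrams can remove
a polynomial tail exactly, without destroying convexity.

\begin{lemma}\label{lem:fork}
Let $f$ be convex, and eventually zero or eventually a polynomial of degree
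less than $e$. Let $G'\geq G$. There is an adapted finite nonnegative
combination $X$ of forked diagrams, with $X_1=\dots=X_k$, such that $f-X_1$
is convex and eventually zero. We can arrange that $X_1=v_X$ on $[G,G']$
and that $v_X$ is as small as we please.
\end{lemma}

\begin{proof}
Suppose that $f$ is eventually a nonzero polynomial of degree $s-1$. Its
leading coefficient is positive by Lemma~\ref{lem:convex}(i), and we may
take it to be $1$. By induction on $s$, it suffices to lower the degree
using one forked diagram. Put $m=c-k-s$. Then $m\geq1$ and $e=m+s-1$.

For $\ell\gg0$, the diagram $\sigma=\sigma(d;k,m,s,\ell)$ is adapted by
\eqref{eq:degrees}, and $\sigma_1=\dots=\sigma_k$ is its row $\rho$. The
weight of a tableau is at most its size. So there is a constant $C$,
independent of $\ell$, such that $\sigma_1=v_\sigma$ on $[G,\ell-C]$. At a
fixed point, $v_\sigma$ is $O(\ell^k)$.

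We compute $\sigma_1$ from \eqref{eq:words}. Let $\Theta$ have shape
$\lambda^{(T)}$ and weight $w_\Theta$. Let $m_\Theta\leq m$ be the number
of letters $\geq z(\Theta)$ among the first $m$ odd letters, and put
$x_\Theta=\rho+T-w_\Theta$. If $m_\Theta=0$, then $\Theta$ contributes to
$\sigma_1(j)$, for $j\geq\rho+T$, a polynomial of degree less than $s$ with
coefficients $O(\ell^k)$. If $m_\Theta\geq1$, it contributes
\begin{equation}\label{eq:sum}
\sum_w\binom{\ell-w+k}{k}\binom{w-w_\Theta+m_\Theta-1}{m_\Theta-1}
\binom{j-x_\Theta-w+s-1}{s-1},
\end{equation}
summed over $w_\Theta\leq w\leq\min(\ell,j-x_\Theta)$.

Let $x^*$ be the largest $x_\Theta$ with $m_\Theta\geq1$. It is attained by
a tableau with $m_\Theta=m$. Indeed, the first $m$ odd letters occupy a
skew shape in $\Theta$. Refill each row of that shape with an initial
segment of these letters. The result is a tableau of the same weight whose
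last row is the first odd letter.

Let $\varphi(j)$ be the polynomial obtained by summing \eqref{eq:sum} over
all $w_\Theta\leq w\leq\ell$, reading the last factor as a polynomial in
$j$, and adding up over all $\Theta$. Then $\sigma_1=\varphi$ on
$[\ell+x^*,\infty)$. For $j-\ell$ bounded, $\varphi-\sigma_1$ is a sum of
boundedly many terms of size $O(\ell^{m-1})$. The leading coefficient of
$\varphi$ is asymptotic to a positive constant times $\ell^{k+m}$; let
$\eta$ be its reciprocal. We take $X=\eta\sigma$. Then $v_X=O(\ell^{-m})$,
and $f-X_1$ eventually has smaller degree than $f$.

It remains to prove that $f-X_1$ is convex for $\ell\gg0$. For
$a\leq\ell-C-k-1$ we have $LX_1(a)=0$, so there is nothing to check. For
larger $a$ the function $f$ is given by its polynomial, and
\begin{equation}\label{eq:split}
L(f-X_1)(a)=L(f-\eta\varphi)(a)+\eta L(\varphi-\sigma_1)(a).
\end{equation}
The last term is zero for $a\geq\ell+x^*$, and it is $O(\ell^{-k-1})$ for
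the boundedly many other $a$.

Suppose that $s\geq2$. The sums \eqref{eq:sum} are Riemann sums, and those
with $m_\Theta=m$ dominate. So, coefficientwise in $x$,
\[
\ell^{1-s}\eta\,\varphi(\ell x)\longrightarrow
\frac{\int_0^1(x-u)^{s-1}u^{m-1}(1-u)^k\,du}{\int_0^1u^{m-1}(1-u)^k\,du}
=\sum_{r=0}^{s-1}(-1)^r\binom{s-1}{r}
\frac{\kappa_{s-1}}{\kappa_{s-1-r}}\,x^{s-1-r}.
\]
Here we used the beta integral and
$\kappa_{s-1-r}=(m+r)(m+r+1)\cdots(m+r+k)$. The terms of degree $s-1$
cancel exactly in $f-\eta\varphi$. Lemma~\ref{lem:convex}(i) therefore
gives, uniformly for $x=a/\ell\geq3/4$,
\[
L(f-\eta\varphi)(a)=a^{-k-1}\ell^{s-1}\kappa_{s-1}
\bigl(x^{s-1}-(x-1)^{s-1}+o(x^{s-2})\bigr)
\qquad(\ell\to\infty).
\]
This is positive. For $a-\ell$ bounded it has order $\ell^{s-k-2}$, so it
dominates the last term of \eqref{eq:split}.

Suppose that $s=1$. The first term of \eqref{eq:split} is then zero. For
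$j-\ell$ bounded,
\[
(\varphi-\sigma_1)(j)=\frac{\ell^{m-1}}{(m-1)!}
\sum_{\Theta:\,m_\Theta=m}\ \sum_{j-x_\Theta<w\leq\ell}
\binom{\ell-w+k}{k}+o(\ell^{m-1}).
\]
Applying $(-\Delta)^{k+1}$ to the inner sum gives $1$ for $j<\ell+x_\Theta$
and $0$ otherwise. Since $x^*$ is attained with $m_\Theta=m$,
Lemma~\ref{lem:convex}(i) shows that $L(\varphi-\sigma_1)(a)>0$ for the
remaining $a<\ell+x^*$.
\end{proof}

\begin{prop}\label{prop:tail}
Let $g^0<g^1<\cdots$ in $\cG$ satisfy $g_1^\nu\to\infty$, and let
$\gamma_\nu>0$ be summable. If the rows of
$Y=\sum_\nu\gamma_\nu\pi_{d\setminus g^\nu}$ are eventually polynomial,
then $Y$ is a finite nonnegative combination of pure and forked diagrams.
\end{prop}

\begin{proof}
The diagram $Y$ is adapted by Lemma~\ref{lem:space}(iii). For
$0\leq i<k$, let $f_i(j)$ be the polynomial that eventually gives its entry
in row $\rho+i$ and degree $j$. Only terms with $j<g^\nu_{i+1}$ contribute
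to this entry. For those terms $|v_{g^\nu}(j)|=O(j^{e+i})$ uniformly, by
\eqref{eq:roots}, and the sum of their coefficients tends to zero as
$j\to\infty$. So $f_i=0$ or $\deg f_i<e+i$. Also $f_i$ is eventually
nonnegative.

Discarding finitely many terms of $Y$ does not change the $f_i$. We may
thus take the first term $g=g^0$ as far out as we like, and assume that row
$\rho+i$ equals $f_i$ on $[g_{i+1},\infty)$. Then $Y$ is $g$-bounded, its
corners are positive, and
\[
Y_l=\sum_{i<l}(-1)^if_i\quad\text{on }[g_l,\infty).
\]

Let $\cP_i=\cP(d\setminus\{g_1,\dots,g_i\},k-i)$. This is the space of
elements of $\cP$ that vanish at $g_1,\dots,g_i$, and its least degree is
$e+i$. We claim that $f_i$ is convex for $\cP_i$ on $[g_{i+1},\infty)$,
once $g$ is far enough out. Fix the auxiliary gaps $b=(G,\dots,G+i-1)$,
which do not depend on $g$. By Lemma~\ref{lem:convex}(i), $f_i$ is convex
for $\cP(d\setminus b,k-i)$ on some interval $[G'',\infty)$. By
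Lemma~\ref{lem:convex}(ii), there is then a nonnegative combination $Z$ of
diagrams with gaps $(b,a+1,\dots,a+k-i)$ such that, on $[G'',\infty)$,
\[
Z_l=0\quad(l\leq i),\qquad Z_l=(-1)^if_i\quad(l>i).
\]
Assume that $g_1\geq G''$. Apply Lemma~\ref{lem:local} to $Z$, with the
tuple $(g_1,\dots,g_i,a,\dots,a+k-i-1)$ and $l=k$. Its conclusion is
exactly the convexity of $f_i$ for $\cP_i$ at $a$. This proves the claim.

Now apply Lemma~\ref{lem:fork} to $f_i$ and $\cP_i$, with $g_{i+1}$ in
place of $G$ and with $G'=g_k+1$. We obtain a combination $X^i$ of forked
diagrams. It is adapted in the original sense and $g$-bounded, and its
corners are as small as we please. On $[g_l,\infty)$ we have
\[
X^i_l=0\quad(l\leq i),\qquad X^i_l=(-1)^i(f_i-r_i)\quad(l>i),
\]
where $r_i$ is convex for $\cP_i$ and eventually zero. So
$X=Y-\sum_iX^i$ is $g$-bounded with nonnegative corners, and
$X_l=\sum_{i<l}(-1)^ir_i$ on $[g_l,\infty)$.

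Expand each $r_i$ by Lemma~\ref{lem:convex}(ii). This gives a finite
nonnegative combination $X'$ of diagrams with gaps
$(g_1,\dots,g_i,a+1,\dots,a+k-i)$ such that $X'_l=X_l$ on $[g_l,\infty)$.
By Lemma~\ref{lem:splice}, $X$ is a finite nonnegative combination of pure
diagrams.
\end{proof}

\begin{lemma}\label{lem:FD}
We have $F\subseteq D$.
\end{lemma}

\begin{proof}
Expand $\beta\in F$ by Proposition~\ref{prop:series}. All terms lie in the
finitely many rows of $\beta$, so only finitely many have the form
$\pi(d_0,\dots,d_p)$. Sort the terms $\pi(d',s)$ into finitely many classes
according to the pair $(\rho(d'),s)$. By the total order, of any two
classes one lies entirely below the other.

Within a class, the integer $\sum_i\lambda_i(d')$ increases strictly as
$d'$ decreases. An infinite class is therefore a decreasing sequence, and
it converges termwise to a degree sequence $d$. Apart from finitely many
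terms it consists of diagrams $\pi(d\setminus g^\nu,s)$, where the $g^\nu$
are increasing $k$-tuples, $k\geq1$, and $g_1^\nu\to\infty$. Call
$[\rho(d),\rho(d)+k-1]$ the \defi{range} of the class. Every $d'$ in a
lower class satisfies $d'\leq d$, so $\rho(d')\leq\rho(d)$. Hence the
ranges of the infinite classes are disjoint.

For a diagram $X$, put $E_r(X)(j)=\sum_{r'\leq r}(-1)^{r'}X_{j-r',j}$. Let
$Y$ be the sum of an infinite class. If $r$ is below its range, then
$E_r(Y)$ is eventually zero. If $r$ is above its range, then $E_r(Y)$ is
eventually $\pm v_Y$. If $r$ is in its range, then $E_r$ is eventually
polynomial on $\beta$ and on all the other classes, and so also on $Y$.
Thus every row of $Y$ is eventually polynomial.

Proposition~\ref{prop:tail}, with $s$ in place of $c$, now applies to each
infinite class. The pure and forked diagrams for $(n,s)$ are among those
for $(n,c)$. So $\beta$ is a nonnegative real combination of finitely many
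generators of $D$. By Carath\'eodory's theorem we may take these to be
linearly independent, and then the coefficients are rational.
\end{proof}

This completes the proofs of Theorems~\ref{thm:cones} and \ref{thm:main}.

\section{Extremal rays and decomposition algorithms}\label{sec:rays}

\begin{proof}[Proof of Theorem~\ref{thm:rays}]
Let $0\neq\beta\in\BQ(R)$, and let $\pi$ occur in its series. For small
rational $\epsilon>0$, the diagram $\beta-\epsilon\pi$ lies in $\VV$ and is
still a nonnegative series of pure diagrams. So it lies in $F=\BQ(R)$. If
$\beta$ is extremal, it is therefore a multiple of $\pi$.

Conversely, let $\pi=\beta+\beta'$ be pure, with $\beta,\beta'\in\BQ(R)$.
Then $0\leq\beta\leq\pi$ and $0\leq H_\beta\leq H_\pi$. If
$\pi=\pi(d_0,\dots,d_p)$, then $H_\beta$ has a pole of order at most $n-p$
at $t=1$, so $\beta$ satisfies the Herzog--K\"uhl equations. If
$\pi=\pi(d,s)$, then $\beta$ defines an element of $\cP(d,c-s)$ of degree
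at most $s-1$, and Lemma~\ref{lem:space}(i) applies. In both cases $\beta$
is a multiple of $\pi$.

For $c\leq2$ there are no forked diagrams, so the pure ones span. For
$c\geq3$, take $R=\kk[x,z]/\<z_1^2,\dots,z_c^2\>$, as
Lemma~\ref{lem:rings} allows. Let
$R'=R/\langle x_1,\dots,x_n,z_1\rangle$ and $M=R'/R'_{\geq2}$. Row $0$ of
$\beta(M)$ equals that of $\beta(R')$, which is bounded and never zero. A
finite decomposition into pure diagrams would have to involve
$\pi((0,1,2,\dots),1)=\beta(R')$. This is impossible, because $R'_2\neq0$
and $M_2=0$.
\end{proof}

\begin{example}
Let $n=0$, $c=3$ and $d=(0,1,2,\dots)$. The diagram
$\sigma_\ell=\sigma(d;1,1,1,\ell)$ for $\ell=0$ is \eqref{eq:example}. The
pure diagram with the single gap $g$ has polynomial $(j+1)(1-j/g)$, and
\[
\sigma_0=\sum_{g\geq1}\frac{2}{(g+1)(g+2)}\,\pi_{d\setminus\{g\}} .
\]
The terms after the first add up to another forked diagram:
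\[
\begin{pmatrix}1&1&1&1&\cdots\\-&1&3&6&\cdots\end{pmatrix}
=\frac13\begin{pmatrix}1&-&-&-&\cdots\\-&3&8&15&\cdots\end{pmatrix}
+\frac13\begin{pmatrix}2&3&3&3&\cdots\\-&-&1&3&\cdots\end{pmatrix}.
\]
The last diagram is $\sigma_1$. This shows concretely how a generator of
$\BQ(R)$ can fail to be extremal without being a finite sum of extremal
diagrams.
\end{example}

An element of $\VV$ is specified by finitely many entries and finitely many
polynomials, so it can serve as the input of an algorithm.

\begin{cor}
There is an algorithm that decides whether a given $\beta\in\VV$ lies in
$\BQ(R)$. If it does, the algorithm writes $\beta$ as a finite nonnegative
combination of pure and forked diagrams.
\end{cor}

\begin{proof}
Alternate between two searches. The first evaluates the inequalities that
define $F$, one at a time. The second tests whether $\beta$ lies in the
cone on the first $N$ generators of $D$, for $N=1,2,\dots$. Each such test
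is a finite linear program, by \eqref{eq:words}. By
Theorem~\ref{thm:cones}, either the first search finds a violated
inequality or the second finds a decomposition.
\end{proof}

\appendix
\section{Hecke algebras}\label{sec:hecke}

We prove Proposition~\ref{prop:pure}. The complex is that of \cite{EFW},
and the use of odd variables is suggested in \cite[\S3]{ErS}. Replacing
symmetric groups by generic Hecke algebras removes the restriction on the
characteristic.

Let $\mathcal H_m$ be the Hecke algebra of the symmetric group $S_m$ over
$K=\kk(q)$, with generators $T_i$ satisfying $(T_i-q)(T_i+1)=0$. Write
$\circ$ for the induction product, and $\mathbf 1_m$ for the character
$T_i\mapsto q$. We use the following standard facts, valid because $q$ is
not a root of unity; see \cite[Chapter~3]{Mat} and
\cite[Chapters~8--10]{GP}.
\begin{itemize}
\item $\mathcal H_m$ is split semisimple, with simple modules $S^\nu$
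indexed by partitions. Induction products with $\mathbf 1_m$ and with the
character $T_i\mapsto-1$ obey the usual Pieri rules.
\item $S^\nu$ has a seminormal basis indexed by standard tableaux. The
tableaux whose first $|\mu|$ entries fill $\mu$ span the $S^\mu$-isotypic
part for $\mathcal H_{|\mu|}$. If exchanging $i$ and $i+1$ in a standard
tableau gives another one, then $T_i$ preserves the plane spanned by the
two basis vectors, and neither of them is an eigenvector. The other basis
vectors are eigenvectors of $T_i$.
\end{itemize}

The sum $\mathcal A=\bigoplus_m\mathbf 1_m$ is an algebra for $\circ$. The
free module $P(\mu)=S^\mu\circ\mathcal A$ contains $S^\nu$ once if
$\nu/\mu$ is a horizontal strip, and otherwise does not contain it. The
next lemma is the Hecke analogue of the nonvanishing of Pieri maps used in
\cite{EFW}.

\begin{lemma}\label{lem:pieri}
Let $\alpha\subseteq\mu\subseteq\nu$, where $\nu/\alpha$ is a horizontal
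strip. Then the image of the map $P(\mu)\to P(\alpha)$ that extends
$S^\mu\subseteq P(\alpha)$ contains $S^\nu$.
\end{lemma}

\begin{proof}
Under the projection $P(\alpha)\to S^\nu$, some vector of $S^\alpha$ maps
to a nonzero $S^\alpha$-isotypic vector $v$ with $T_iv=qv$ for all
$i>|\alpha|$. The set of tableaux in the support of $v$ is closed under the
exchanges of $i$ and $i+1$, for $i>|\alpha|$, that preserve standardness.
Such exchanges connect all standard fillings of $\nu/\alpha$. So some
tableau in the support has its first $|\mu|$ entries in $\mu$. Hence
$\mathcal H_{|\mu|}v$ contains $S^\mu$. This module lies in the image of
\[
S^\alpha\circ\mathbf 1_{|\mu|-|\alpha|}\subseteq
S^\alpha\circ\mathbf 1_{|\nu|-|\alpha|}.
\]
So the projection is nonzero on the unique copy of $S^\mu$ in the left-hand
side, and that copy lies in the image of $P(\mu)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pure}]
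The partition $\lambda^{(i)}$ is obtained from $\lambda^{(i-1)}$ by adding
$d_i-d_{i-1}$ boxes to row $i$. So there are maps
$P(\lambda^{(i)})\to P(\lambda^{(i-1)})$. Put $\lambda_{-1}=\infty$, and
let $\mathcal X_i$ be the set of partitions $\nu$ with
\[
\lambda_{r-1}<\nu_r\leq\lambda_{r-2}+1\quad(1\leq r\leq i),\qquad
\lambda_r\leq\nu_r\leq\lambda_{r-1}\quad(r>i).
\]
These sets are disjoint, and the constituents of $P(\lambda^{(i)})$ are
indexed by $\mathcal X_i\cup\mathcal X_{i+1}$. The $i$th map is zero on the
constituents in $\mathcal X_{i+1}$, which do not occur in its target. It is
injective on those in $\mathcal X_i$, by Lemma~\ref{lem:pieri}. We thus
have a resolution of a module with constituents $\mathcal X_0$. For
$\nu\in\mathcal X_0$ we have
$0\leq|\nu|-|\lambda^{(0)}|\leq\lambda_0=\rho-d_0$.

Let $V=B_1$, and define an operator on $V\otimes V$ by
\[
x_i\otimes x_j\longmapsto
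\begin{cases}
\varepsilon_{ij}q\,x_j\otimes x_i&i<j,\\
(q-1)\,x_i\otimes x_j+\varepsilon_{ji}\,x_j\otimes x_i&i>j,\\
q\,x_i\otimes x_i&i=j\leq n,\\
-x_i\otimes x_i&i=j>n.
\end{cases}
\]
Letting it act on adjacent factors makes $V^{\otimes m}$ a right
$\mathcal H_m$-module. To see this, rescale each word by the product of
$\varepsilon_{ij}q$ over its inversions. On the words of a fixed content,
the formulas become those of the module induced from a Young subalgebra,
with the character $q$ on the blocks of even letters and $-1$ on the blocks
of odd letters. By the Pieri rules, the multiplicity of $S^\mu$ in this
module is the number of $(n|s)$-tableaux of shape $\mu$ with that content.

The functor $\Psi(X)=V^{\otimes m}\otimes_{\mathcal H_m}X$ is exact, is
graded by content, and takes $\circ$ to $\otimes$. The image of $T_1-q$ on
$V\otimes V$ is the space of relations of $B$, so $\Psi(\mathcal A)=B$. Now
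apply $\Psi$ to the resolution above, and place $\Psi(S^\nu)$ in degree
$d_0+|\nu|-|\lambda^{(0)}|$. The terms become
$\Psi(S^{\lambda^{(i)}})\otimes B(-d_i)$. The resolution is minimal because
$d$ is strictly increasing.
\end{proof}

\end{document}
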